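\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\pt}{[\operatorname{pt}]}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Galkin's lower bound for K-semistable Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Galkin's lower bound conjecture for every K-semistable Fano
manifold $X$: quantum multiplication by $c_1(X)$ has spectral radius
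at least $\dim X+1$, with equality only for projective space. This
covers all K\"ahler-Einstein Fano manifolds, and in particular all flag
varieties $G/P$. The proof combines the positivity of Gromov-Witten
invariants with one point constraint and the existence of rational
curves on which the canonical extension of the tangent bundle is almost
balanced.
\end{abstract}
\maketitle

\section{Introduction}

A Fano manifold is a smooth connected complex projective variety $X$
whose first Chern class $c_1=c_1(T_X)$ is ample. Its small quantum
product $*$ is polynomial in the quantum parameters, so we may set all
of them equal to $1$. The \textit{spectral radius} of $X$ is
$$
\rho(X):=\max\{|\lambda|:\lambda\text{ is an eigenvalue of }
c_1*:H^{\operatorname{ev}}(X,\C)\to H^{\operatorname{ev}}(X,\C)\}.
$$
This number is the subject of Conjecture $\cO$ and enters Gamma
conjecture I of Galkin, Golyshev and Iritani \cite{GGI}.

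Galkin \cite{Galkin} conjectured that a Fano manifold of dimension $n$
satisfies
\begin{equation}\label{galkin}
\rho(X)\geq n+1,\quad\text{with equality if and only if }X\cong\PP^n.
\end{equation}
The conjecture has been verified in families whose quantum cohomology is
explicitly known. Among them are Grassmannians (Evans, Schneider,
Shifler, Short and Warman \cite{ESSSW}), Lagrangian and maximal
orthogonal Grassmannians (Cheong and Han \cite{CH}), del Pezzo surfaces
(see Hu, Ke, Li and Yang \cite{HKLY}) and Fano complete intersections
(Ke \cite{Ke}). On the other hand, Hu, Ke, Li and Su \cite{HKLS} found
counterexamples among the toric manifolds
$\PP_{\PP^{n-1}}(\cO\oplus\cO(3))$, so some hypothesis on $X$ is needed.
As far as we know, \eqref{galkin} has remained open even for flag
varieties $G/P$.

In this paper we prove that \eqref{galkin} \textit{holds for every
K-semistable Fano manifold} (Theorem \ref{main}). There is no
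restriction on the dimension or the Picard number. In particular
\eqref{galkin} holds whenever $X$ has a K\"ahler-Einstein metric.

Our strategy resembles that of Caviedes Castro \cite{CC}, who showed that the
quantum Euler class of $G/P$ is not nilpotent. His argument has two
steps: the relevant Gromov-Witten invariants are nonnegative, so nothing
cancels, and the existence of a suitable rational curve makes one of
them nonzero. The inequality \eqref{galkin} is a quantitative form of
the statement that $c_1$ is not nilpotent, and we prove it with two
analogous steps. Since $X$ has no Schubert basis, we apply them to the
invariants
$$
G_d=\sum_{c_1\cdot\beta=d}\langle\pt\psi^{d-2}\rangle_{0,1,\beta},
$$
whose growth bounds $\rho(X)$ from below.

For the first step, we identify $G_d$ with the volume of an affine cone
$Z_d$ whose general point is a rational curve through a fixed very
general point of $X$. A single curve then gives a lower bound for
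$G_d$. The bound depends on how the \textit{canonical extension}
$0\to\cO_X\to E\to T_X\to0$ splits along the curve, and the number $n+1$
in \eqref{galkin} appears as the rank of $E$. For the second step, we
construct rational curves along which $E$ is almost balanced. Here we
use a theorem of Tian \cite{Tian} and Li \cite{Li}, by which $E$ is
slope semistable when $X$ is K-semistable. The strict inequality for
$X\not\cong\PP^n$ comes from the singularities of $Z_d$.

The paper ends with a bound that holds for all Fano manifolds. It reads
$\rho(X)\geq\prod_ip_i^{-p_i}$, where $p_0,\dots,p_n$ are the normalized
Harder-Narasimhan slopes of $E$.

\section*{Acknowledgments}

Several ideas are borrowed. Graph spaces and their map to spaces
of polynomials are due to Givental \cite{Givental}. For $G/P$, the
description of the $J$-function by equivariant volumes of spaces of
based quasimaps is due to Braverman \cite{Braverman}. We also recall
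lower bounds for point descendants by free curves from a 2026 OpenAI
preprint on the generalized Mukai conjecture. We have not been able to
check that text and use no statement from it, but we claim no priority
for the positivity of $G_d$. The proof of Theorem \ref{cone} is a
variant of Mori's bend and break \cite{Mori}, and we recall its first
step from work of Jovanovic, Lehmann and Riedl on free curves of higher
genus. In Theorem \ref{splitting}, the gluing of conjugate curves
follows Koll\'ar \cite{KollarLocal}, and the Grauert-M\"ulich argument
follows Patel, Riedl and Tseng \cite{PRT} and Lehmann and Riedl
\cite{LR}.

\section{Weighted Cones and their Volume}

This section contains two elementary facts about affine varieties with a
contracting action of $\C^*$. For multiplicities we refer to Fulton
\cite[Section 4.3]{Fulton} and Brion \cite[Section 4]{Brion}.

Let $\A$ be a complex vector space on which $\C^*$ acts linearly with
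positive weights. A \textbf{cone} is a reduced closed invariant
subscheme $Z\subset\A$ of pure dimension $d$. Let $\C[Z]_{\leq k}$ be
the space of regular functions of weighted degree at most $k$. The
\textbf{volume} of $Z$ is
$$
\vol(Z):=\lim_{k\to\infty}\frac{d!}{k^d}\dim\C[Z]_{\leq k}.
$$
It is additive over irreducible components. It is also the equivariant
multiplicity of $Z$ at the origin: if $u$ is the equivariant Euler class
of the line of weight one, then in the localized equivariant Chow group
of $\A$
\begin{equation}\label{eqmult}
[Z]=\vol(Z)\,u^{-d}\,[0].
\end{equation}

\begin{theorem}\label{bezout}
Let $Z$ be a cone of dimension $d$, and let $g_1,\dots,g_d$ be
polynomials of weighted degrees at most $w_1,\dots,w_d$, where
$w_i\geq1$. If $P\in Z$ is isolated in its fiber under
$g=(g_1,\dots,g_d):Z\to\C^d$, then
$$
\vol(Z)\geq\frac{\mult_P(Z)}{w_1\cdots w_d}.
$$
\end{theorem}
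\begin{proof}
By additivity we may assume that $Z$ is irreducible. The map $g$ is
dominant and generically finite. Its degree $\delta$ is at least its
local degree at $P$. This local degree is the multiplicity of the ideal
$(g_i-g_i(P))_i\subset\cO_{Z,P}$, so $\delta\geq\mult_P(Z)$.

Choose $h_1,\dots,h_\delta\in\C[Z]$ linearly independent over
$\C(g_1,\dots,g_d)$. The functions $h_jg_1^{\nu_1}\cdots g_d^{\nu_d}$
are linearly independent over $\C$. Counting those of weighted degree at
most $k$ gives
$$
\dim\C[Z]_{\leq k}\geq\frac{\delta\,k^d}{d!\,w_1\cdots w_d}-O(k^{d-1}).
\qedhere
$$
\end{proof}

\begin{theorem}\label{limit}
Let $Y\subset\A$ be a nonempty constructible set of dimension $D$. The
set of limits of convergent sequences $\epsilon_\nu\cdot y_\nu$, with
$y_\nu\in Y$, $\epsilon_\nu\in\C^*$ and $\epsilon_\nu\to0$, contains a
variety of dimension $D$.
\end{theorem}
\begin{proof}
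We may assume that $Y$ is irreducible. The closure of
$\{(\epsilon\cdot y,\epsilon):y\in Y,\ \epsilon\in\C^*\}$ in
$\A\times\C$ is the same in the Zariski and classical topologies, and it
is irreducible of dimension $D+1$. Its fiber over $\epsilon=0$ contains
the origin, because the weights are positive. Hence that fiber has
dimension $D$.
\end{proof}

\section{Quantum Cohomology and the Quantum Period}

We next recall how Gromov-Witten invariants bound the spectral radius.
The estimate is known (compare \cite{GGI} and \cite{GHIKLS}), and we
include its short proof. Our conventions are those of Cox and Katz
\cite{CK}.

From now on $X$ is a Fano manifold of dimension $n\geq2$; in dimension
one there is only $\PP^1$. The \textbf{degree} of a curve class $\beta$
is $c_1\cdot\beta$. Let $\{\phi_a\}$ and $\{\phi^a\}$ be Poincar\'e dual
bases of $H^{\operatorname{ev}}(X,\C)$, and put
$$
C(t)\gamma:=\sum_{\beta,a}t^{c_1\cdot\beta}
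\langle c_1,\gamma,\phi_a\rangle_{0,3,\beta}\,\phi^a.
$$
This is a polynomial in $t$, and $\rho(X)$ is the spectral radius of
$C(1)$. The \textbf{quantum period} of $X$ is
$G(t):=1+\sum_{d\geq2}G_dt^d$, with $G_d$ as in the Introduction.

\begin{theorem}\label{growth}
We have $\displaystyle\limsup_{d\to\infty}(d!\,|G_d|)^{1/d}\leq\rho(X)$.
\end{theorem}
\begin{proof}
Since $c_1\cup\pt=0$, the quantum differential equation
\cite[Section 10.2]{CK} says that
$$
v(t):=\pt+\sum_{\beta\neq0}\sum_{k\geq0}\sum_a t^{c_1\cdot\beta}
\langle\pt\psi^k,\phi_a\rangle_{0,2,\beta}\,\phi^a
$$
satisfies $tv'=C(t)v$. The only finite singularity of this system is a
simple pole at $0$, so $v$ is entire. The string equation gives
$\int_Xv(t)=G(t)$.

Let $\Theta$ act on $H^{2j}(X,\C)$ as multiplication by $j$. By the
dimension axiom $C(t)=t\cdot t^{-\Theta}C(1)t^{\Theta}$. Thus
$w=t^\Theta v$ satisfies $w'=(C(1)+\Theta/t)w$. Given $r>\rho(X)$,
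choose a norm for which $\|C(1)\|<r$. Gr\"onwall's inequality along rays
gives $|G(t)|\leq Ke^{r|t|}$ for some constant $K$. Cauchy's estimate on
the circle $|t|=d/r$ then gives $|G_d|\leq K(er/d)^d$, and we conclude
by Stirling's formula.
\end{proof}

\section{Geometry of Fano manifolds}

Here we collect what we need about rational curves and about stability.
The basic reference for rational curves is Koll\'ar's book
\cite{Kollar}.

A map $f:\PP^1\to X$ is \textbf{free} if $f^*T_X$ is globally generated.
Constant maps are free, and a nonconstant free map has degree at least
$2$. We use the following facts.

\begin{enumerate}
\item[(F1)] For each $d$, the images of all non-free maps of degree at
most $d$ lie in a proper closed subset $\Sigma_d\subset X$
\cite[II.3.10--11]{Kollar}.
\item[(F2)] The space of free maps is smooth, and the evaluation
$f\mapsto f(\infty)$ is smooth on it. The fiber through $f$ has tangent
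space $H^0(f^*T_X(-\infty))$, of dimension $\deg f$. A general
deformation of a free map avoids any given closed subset of codimension
two \cite[II.3.5, II.3.7]{Kollar}.
\item[(F3)] The classes of free maps span the real vector space $N_1(X)$
of numerical curve classes.
\end{enumerate}
For (F3), recall that $N_1(X)$ is spanned by rational curves, by the
cone theorem. Since $X$ is rationally connected, we can attach to any
rational curve many free curves that pass through very general points. A
subcomb with at least one tooth can be smoothed \cite[II.7.9]{Kollar},
and the smoothing is free by (F1).

\begin{theorem}[Kebekus \cite{Kebekus}, Araujo \cite{Araujo}]
\label{minimal}
Suppose that $X$ has Picard number one and $X\not\cong\PP^n$. Let $\ell$
be the least degree of a nonconstant free map. For general $y\in X$, let
$M_y$ be the space of one-pointed genus zero stable maps of degree
$\ell$ that send the marked point to $y$. Then $M_y$ is smooth and
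projective of dimension $\ell-2$. Its members are irreducible, free,
birational onto their images and immersed at the marked point, and
$$
\int_{M_y}\psi^{\ell-2}\geq2.
$$
\end{theorem}
\begin{proof}
If $y\notin\Sigma_\ell$, a nonconstant component through $y$ is free. By
minimality it is the only component, and it is not a multiple cover.
This gives smoothness and the dimension.

By \cite[Theorems 3.3 and 3.4]{Kebekus}, for general $y$ the members are
immersed at the marked point, and the tangent direction defines a finite
morphism $\tau:M_y\to\PP(T_yX)$. As $\psi=\tau^*c_1(\cO(1))$, the
integral is a positive integer. If it equals $1$, then $M_y$ is
irreducible and $\tau(M_y)$ is a linear subspace. In that case, by
\cite[Theorem 1.1]{Araujo}, a dense open subset of $X$ is a
$\PP^{\ell-1}$-bundle. Its base is a point, since otherwise a nonzero
effective divisor, necessarily ample, would miss a fiber. Hence
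$X\cong\PP^n$, a contradiction.
\end{proof}

Fix a rational number $m>0$ such that $H=mc_1$ is the class of a very
ample line bundle, and embed $X\subset\PP^N$ by it. The
\textbf{canonical extension} $E\subset\cO_X(1)^{N+1}$ is the preimage of
$T_X$ in the Euler sequence. Thus $E(-1)$ is the bundle of tangent
spaces to the affine cone over $X$, and
$$
0\to\cO_X\to E\to T_X\to0
$$
is an extension whose class is a nonzero multiple of
$c_1\in H^1(X,\Omega_X)$. The bundle $E$ has rank $n+1$ and first Chern
class $c_1$. K-semistability enters our argument only through the next
result.

\begin{theorem}[Tian \cite{Tian}, Li \cite{Li}]\label{tianli}
If $X$ is K\"ahler-Einstein, or more generally K-semistable, then $E$ is
slope semistable with respect to $c_1$.
\end{theorem}

For an ample divisor class $L$, put
$\alpha:=L^{n-1}/(c_1\cdot L^{n-1})\in N_1(X)$. The \textbf{normalized
slopes} $p_0\geq\dots\geq p_n$ of $E$ are the slopes with respect to
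$\alpha$ of its Harder-Narasimhan quotients, each repeated according to
its rank. They sum to $1$, and every subsheaf $F\subset E$ of rank $s$
satisfies
\begin{equation}\label{polygon}
c_1(F)\cdot\alpha\leq p_0+\dots+p_{s-1}.
\end{equation}
If $E$ is semistable with respect to $L$, then every $p_i$ equals
$1/(n+1)$.

Let $C$ be a general complete intersection curve of divisors in a
sufficiently large multiple of $L$. Then $T_X|_C$ is ample. When $E$ is
semistable, this holds because $E|_C$ is semistable of positive degree
(Mehta and Ramanathan \cite{MR}), hence ample (Hartshorne
\cite{Hartshorne}). For an arbitrary Fano manifold it is a theorem of
Peternell \cite{Peternell} (see also Ou \cite{Ou}), which we need only
for Section \ref{last}. It follows that $E|_C$ is nef and that
$p_i\geq0$.

\section{Positivity of the Quantum Period}

We now carry out the positivity step by showing that $G_d$ is the volume
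of a cone. Fix a very general point $x\in X$; in particular $x$ lies in
no $\Sigma_d$. Fix also a lift $\hat x\in\C^{N+1}$. A map $f:\PP^1\to X$
is \textbf{based} if $f(\infty)=x$. Every based map is free.

Let $d\geq2$ be the degree of a curve, put $e=md$, and let
$$
\A_d:=\{P\in\C[z]^{N+1}:P(z)=\hat xz^e+\text{terms of lower degree}\}.
$$
The group $\C^*$ acts by $(\epsilon\cdot P)(z)=\epsilon^eP(z/\epsilon)$.
We take $\hat xz^e$ as the origin, so that the coefficients of $z^{e-j}$
are the coordinates of weight $j$. A based map $f$ of degree $d$ is
given by a unique $P_f\in\A_d$. Let $Z_d\subset\A_d$ be the closure of
the set of all such $P_f$. By (F2), it is empty or a cone of dimension
$d$.

Consider genus zero stable maps to $X\times\PP^1$ of class $(\beta,1)$
with $c_1\cdot\beta=d$. Such a map consists of the graph of a map
$f:\PP^1\to X$, the \textbf{handle}, and of trees of rational curves
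lying over finitely many points $z_j\in\PP^1$. The maps with no tree
over $\infty$ form an open substack, on which $f(\infty)$ defines a
morphism to $X$. Let $\cG_d$ be the fiber of this morphism over $x$. By
Gysin pullback it carries an equivariant virtual class of dimension $d$.

Givental's morphism (see \cite{Givental} and \cite[Lemma 2.6]{LLY})
restricts to a proper equivariant morphism
$$
\varphi:\cG_d\to\A_d,\qquad \varphi=P_f(z)\prod_j(z-z_j)^{md_j},
$$
where $d_j$ is the degree of the tree over $z_j$. The based maps of
degree $d$ form an open subset $\cG^\circ_d\subset\cG_d$, on which
$\varphi$ is injective.

A \textbf{free comb} is a point of $\cG_d$ all of whose trees are
irreducible and free. We call these trees its \textbf{teeth}. On a free
comb the pullback of $T_X$, twisted by $-\infty$, has no $H^1$.
Consequently $\cG_d$ is smooth of dimension $d$ at that point, and the
nodes can be smoothed independently. In particular, free combs lie in
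the closure of $\cG_d^\circ$.

\begin{theorem}\label{positivity}
We have $G_d=\vol(Z_d)$.
\end{theorem}
\begin{proof}
We first show that $\varphi(\cG_d\setminus\cG_d^\circ)$ has dimension
less than $d$. The handles $f$ of degree $d_0<d$ form a family of
dimension $d_0$. Given $f$, a point $z_j$ with $f(z_j)\in\Sigma_d$ lies
in a finite set, since $f(\infty)\notin\Sigma_d$. If
$f(z_j)\notin\Sigma_d$, then the tree over $z_j$ contains a nonconstant
free curve. As $X$ is Fano, this gives $d_j\geq2$, and there are at most
$(d-d_0)/2$ such points. The resulting polynomials therefore form a set
of dimension at most $d_0+(d-d_0)/2<d$.

On $\cG_d^\circ$ the virtual class is the fundamental class. Hence
$\varphi_*[\cG_d]^{\operatorname{vir}}=[Z_d]$ in the equivariant Chow
group of $\A_d$.

A fixed point of $\cG_d$ has constant handle $x$ and a single tree,
which lies over $0$. So the fixed locus is the fiber over $x$ of the
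evaluation map on $\bigsqcup_\beta\overline{\mathcal M}_{0,1}(X,\beta)$.
Its virtual normal bundle has Euler class $u(u-\psi)$; the two factors
come from moving the tree and from smoothing the node. Virtual
localization (Graber and Pandharipande \cite{GP}) gives
$$
\varphi_*[\cG_d]^{\operatorname{vir}}
=\sum_{c_1\cdot\beta=d}
\Bigl\langle\frac{\pt}{u(u-\psi)}\Bigr\rangle_{0,1,\beta}[0]
=G_d\,u^{-d}\,[0].
$$
Now compare with \eqref{eqmult}.
\end{proof}

\begin{example}[Projective spaces and quadrics]
For $X=\PP^n$ with its linear embedding, $d=(n+1)e$ and $Z_d=\A_d$. Thus
$G_d=1/(e!)^{n+1}$. The relation $H^{*(n+1)}=1$ shows that
$\rho(\PP^n)=n+1$.

For a smooth quadric $\{Q=0\}\subset\PP^{n+1}$ we have $d=ne$. The cone
$Z_d$ is the complete intersection defined by the coefficients of
$Q(P(z))$, which have weights $1,\dots,2e$. We recover Givental's
formula $G_d=(2e)!/(e!)^{n+2}$, and Theorem \ref{growth} gives
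$\rho(X)\geq n\,4^{1/n}$. For the Grassmannian $G(2,4)$ this is
$4\sqrt2>5$.
\end{example}

\section{Existence of balanced rational curves}

We turn to the existence step. The stability of $E$ concerns complete
intersection curves, so we first approximate their classes by classes of
rational curves. This is automatic when the Picard number is one.

\begin{theorem}\label{cone}
Let $C\subset X$ be a smooth connected curve such that $T_X|_C$ is
ample. Then $[C]$ lies in the closed convex cone of $N_1(X)$ generated
by the classes of free maps.
\end{theorem}
\begin{proof}
Suppose not. Then some real divisor class is negative on $C$ and
nonnegative on all free maps. After adding a small ample class we may
assume that it is rational. Adding a small positive multiple of it to
$c_1$, we get an ample rational class $A$ such that
\begin{equation}\label{separate}
c_1\cdot C>A\cdot C,\qquad
c_1\cdot\beta\leq A\cdot\beta\ \text{ for every class $\beta$ of a free map.}
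\end{equation}
Let $g$ be the genus of $C$. Fix a finite map $\pi:C\to\PP^1$ of some
degree $r$, unramified over $\infty$, and write
$\Delta=\pi^{-1}(\infty)=t_1+\dots+t_r$.

\smallskip
\textit{Step 1: there is a map $f:C\to X$ with $H^1(f^*T_X(-\Delta))=0$
and}
$$
D:=h^0(f^*T_X(-\Delta))>B:=A\cdot f_*[C].
$$
Spread out $X$, $C$, $\Delta$ and a multiple of $A$ over a finitely
generated ring $R\subset\C$, keeping $X$ and $C$ smooth and $T_X|_C$
ample. Over a closed point with residue field $\mathbb F_q$, let $f_j$
be the composition of the $q^j$-power Frobenius of the reduction of $C$
with the inclusion into the reduction of $X$.

By ampleness there is $\eta>0$ such that every quotient line bundle of
$f_j^*T_X$ has degree at least $\eta q^j$. If $\eta q^j>2g-2+r$, Serre
duality gives $H^1(f_j^*T_X(-\Delta))=0$. Then the relative scheme of
morphisms is smooth over $\operatorname{Spec}R$ at $f_j$
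\cite[II.1.7]{Kollar}, so every neighborhood of $f_j$ dominates
$\operatorname{Spec}R$. By semicontinuity we obtain a map $f:C\to X$
over $\C$ with the same degrees and the same vanishing. For this map
$$
D=q^jc_1\cdot C+n(1-g-r),\qquad B=q^jA\cdot C,
$$
and $D>B$ for large $j$.

\smallskip
\textit{Step 2: a family of polynomials.} Let $\Sigma=\Sigma_d$, where
$d$ bounds the degree of all curves of $A$-degree at most $B$.
Evaluation at $t_1,\dots,t_r$ is smooth at $f$. So we may deform $f$
until the points $x_i=f(t_i)$ are distinct and lie outside $\Sigma$. The
deformations $h$ of $f$ with $h(t_i)=x_i$ for all $i$ form a variety of
dimension $D$. For each of them, consider the norm
$$
F_h:\PP^1\to\PP(\operatorname{Sym}^r\C^{N+1}),\qquad
F_h(z)=\prod_{t\in\pi^{-1}(z)}h(t).
$$
It has degree $e=H\cdot f_*[C]$, so it is given by a unique vector of
polynomials $P_h$ with leading term $\hat x_1\cdots\hat x_r\,z^e$, where
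the $\hat x_i$ are fixed lifts. The map $h\mapsto P_h$ is injective,
because $F_h$ determines $h$ near $t_1$. Its image $Y$ is therefore a
constructible set of dimension $D$ in an affine space, on which $\C^*$
acts by the same formula as on $\A_d$.

\smallskip
\textit{Step 3: rescaling.} Let $P=\lim\epsilon_\nu\cdot P_{h_\nu}$ with
$\epsilon_\nu\to0$. Let $s_i$ be the local section of $\pi$ with
$s_i(\infty)=t_i$. The maps
$$
u_{\nu,i}(z):=h_\nu(s_i(z/\epsilon_\nu))
$$
are defined on discs that exhaust $\PP^1\setminus\{0\}$, and
$\epsilon_\nu\cdot P_{h_\nu}$ represents their product. For a K\"ahler
form in the class $A$, their areas add up to at most $B$.

By Gromov compactness and removal of singularities \cite[Chapters 4 and
5]{MS}, a subsequence converges outside a finite set to maps
$u_i:\PP^1\to X$. If $z_0\neq0$ and the convergence to $u_i$ is not
uniform near $z_0$, then a nonconstant rational curve through $u_i(z_0)$
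bubbles off. The $A$-degrees of the $u_i$ and of the bubbles add up to
at most $B$.

Since the leading term is fixed, the products converge uniformly near
$\infty$. Thus each $u_{\nu,i}$ maps a fixed disc around $\infty$ into a
small ball around $x_i$. By Montel's theorem $u_i(\infty)=x_i$. In
particular $u_i$ is free and $u_i^{-1}(\Sigma)$ is finite.

Write $P=bP'$, where $b$ is a monic polynomial and $P'$ has no zeros.
Then $P'$ represents $u_1\cdots u_r$, so it is determined by the $u_i$.
Bubbling occurs at every root $z_0\neq0$ of $b$. Otherwise, choose a
linear form $\lambda$ with $\lambda(P'(z_0))\neq0$. By uniform
convergence, $\lambda(\epsilon_\nu\cdot P_{h_\nu})$ would have no zero
near $z_0$ for large $\nu$. By Hurwitz's theorem neither would
$b\,\lambda(P')$, which is absurd.

Let $k$ be the number of distinct roots of $b$ outside the finite set
$\{0\}\cup\bigcup_iu_i^{-1}(\Sigma)$. At each of them there is a bubble
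through a point outside $\Sigma$, and this bubble is free. By
\eqref{separate},
$$
\deg u_1+\dots+\deg u_r+k\leq B.
$$
By (F2), $u_i$ moves in a family of dimension $\deg u_i$. Once the $u_i$
are fixed, $b$ depends on $k$ parameters. Hence all the limits $P$ lie
in a finite union of constructible sets of dimension at most $B<D$. This
contradicts Theorem \ref{limit}.
\end{proof}

The \textbf{splitting type} of a map $f:\PP^1\to X$ is the sequence
$a_0\geq\dots\geq a_n$ such that $f^*E\cong\bigoplus_i\cO(a_i)$. Its sum
is $\deg f$, and $a_n\geq0$ if $f$ is free.

\begin{theorem}\label{splitting}
Let $p_0,\dots,p_n$ be the normalized slopes of $E$ for an ample class
$L$. There is a sequence of based maps, with degrees $d\to\infty$, whose
splitting types satisfy
\begin{equation}\label{majorize}
a_0+\dots+a_{s-1}\leq d\,(p_0+\dots+p_{s-1})+o(d)
\qquad(1\leq s\leq n+1).
\end{equation}
In particular, if $E$ is semistable with respect to $L$, then
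$a_i=d/(n+1)+o(d)$ for all $i$.
\end{theorem}
\begin{proof}
Call an irreducible component $M$ of the space of free maps
\textit{good} if the general fiber of $M\to X$, $f\mapsto f(\infty)$, is
irreducible.

\smallskip
\textit{Step 1: good components.} Let $\beta=\sum k_i\beta_i$, where the
$k_i$ are positive integers and the $\beta_i$ are classes of nonconstant
free maps. We claim that every sufficiently divisible multiple $k\beta$
is the class of a good component.

Work over an algebraic closure of $\C(X)$, with the generic point of $X$
as base point. The components of the space of free maps correspond to
the Galois orbits of components of the space of based maps. The good
ones correspond to orbits with one element. Let $S_i$ be the set of
components of the space of based maps of class $\beta_i$. Consider the
free combs with constant handle that have $kk_i/|S_i|$ teeth from each
member of each $S_i$. They form an irreducible, Galois invariant family
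of smooth points. So they lie in the closure of a unique component of
the space of based maps of class $k\beta$, and this component is Galois
invariant. This proves the claim.

Apply Theorem \ref{cone} to a complete intersection curve for $L$.
Together with the claim, it gives good components $M$ whose classes
$\beta$ and degrees $d$ satisfy $d\to\infty$ and $\beta/d\to\alpha$. Let
$a_0\geq\dots\geq a_n$ be the general splitting type on $M$, and replace
$M$ by the open set where it occurs. As $x$ is very general, $M$
contains a based map.

\smallskip
\textit{Step 2: gaps give subsheaves.} Suppose that $a_{s-1}\geq a_s+2$.
For $f\in M$, let $\cF_f\subset f^*E$ be the subbundle
$\cO(a_0)\oplus\dots\oplus\cO(a_{s-1})$. It is independent of the
splitting and varies algebraically with $f$.

Let $\mathcal K$ be the kernel of $H^0(f^*T_X)\otimes\cO\to f^*T_X$. It
has no cohomology, so it is a sum of copies of $\cO(-1)$. Its fiber at
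$t$ is the tangent space at $f$ to $\{h\in M:h(t)=f(t)\}$.
Differentiating the subspace $(\cF_h)_t\subset E_{f(t)}$ along this set
gives a bundle map
$$
\mathcal K\to\mathcal Hom(\cF_f,f^*E/\cF_f).
$$
This map is zero, since the summands of the target have degree at most
$-2$.

As $M$ is good, $(\cF_f)_\infty$ depends only on $f(\infty)$ when this
point is general. So it defines a saturated subsheaf $F\subset E$ of
rank $s$, which is a subbundle outside a set of codimension two. By
invariance under reparametrization and by (F2), we have $f^*F=\cF_f$ for
general $f$. Thus $a_0+\dots+a_{s-1}=c_1(F)\cdot\beta$.

\smallskip
\textit{Step 3: the estimate.} Choose $c>0$ such that all the bundles
$(\Lambda^sE)^\vee(cH)$ are globally generated. Then $cH-c_1(F)$ is
effective for every subsheaf $F\subset E$. The class $\alpha$ is
positive on all nonzero pseudoeffective divisor classes. Hence, for
fixed $0<\eta<1$, the class $\beta/d-(1-\eta)\alpha$ is eventually
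nonnegative on all effective divisors. Its $H$-degree is $m\eta$, so
\eqref{polygon} gives
$$
c_1(F)\cdot\beta/d\leq(1-\eta)(p_0+\dots+p_{s-1})+cm\eta.
$$
This proves \eqref{majorize} whenever $a_{s-1}\geq a_s+2$. It is trivial
for $s=0$ and $s=n+1$. Between two consecutive such values of $s$, the
$a_i$ differ by at most $n$, so the left side of \eqref{majorize} is an
affine function of $s$ up to a bounded error. Since
$p_0+\dots+p_{s-1}$ is concave in $s$, the inequality holds for all $s$.

The last assertion follows from the case $s=1$ and from $\sum a_i=d$.
\end{proof}

\section{Spectral radius of a K-semistable Fano manifold}

We now combine the two steps. To obtain a strict inequality, we apply
Theorem \ref{bezout} at points where $Z_d$ has exponentially large
multiplicity.

\begin{theorem}\label{multiplicity}
Suppose that $X\not\cong\PP^n$. There are an integer $\ell\geq2$ and a
dense open set $X^\circ\subset X$, independent of $x$, with the
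following property. Let $f$ be a based map of degree $d_0$, let
$z_1,\dots,z_k\in\C$ be distinct points with $f(z_j)\in X^\circ$, and
put $d=d_0+k\ell$. Then
$$
P:=P_f(z)\prod_{j=1}^k(z-z_j)^{m\ell}
$$
lies in $Z_d$, and $\mult_P(Z_d)\geq2^k$.
\end{theorem}
\begin{proof}
Let $\cG'$ be the closure of $\cG_d^\circ$ in $\cG_d$. The map
$\varphi:\cG'\to Z_d$ is proper and birational. The fiber
$\varphi^{-1}(P)\subset\cG_d$ consists of the stable maps with handle
$f$ and a tree of degree $\ell$ over each $z_j$.

\smallskip
\textit{Picard number at least two.} By (F3) there are two free maps
with non-proportional classes. Passing to multiple covers, we obtain
distinct classes $\gamma,\gamma'$ of free maps with the same degree
$\ell$. Let $X^\circ$ be the open set of points that lie on free curves
of both classes.

For each of the $2^k$ ways of assigning $\gamma$ or $\gamma'$ to the
points $z_j$, there is a free comb in $\varphi^{-1}(P)$ with teeth of
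these classes. This comb lies in $\cG'$. The class of the tree over
$z_j$ is locally constant on $\varphi^{-1}(P)$, so the fiber of
$\cG'\to Z_d$ over $P$ has at least $2^k$ connected components. By Stein
factorization, $Z_d$ has at least $2^k$ analytic branches at $P$.

\smallskip
\textit{Picard number one.} Take $\ell$ as in Theorem \ref{minimal}, and
let $X^\circ$ be a dense open set on which that theorem holds. As a set,
the fiber over $P$ is $W:=\prod_jM_{f(z_j)}$. It consists of free combs
without automorphisms, so near $W$ the stack $\cG_d=\cG'$ is smooth and
has trivial stabilizers.

Let $S$ be the stratum of combs with $k$ teeth. Near $W$, it maps
smoothly to the space of handles and positions $z_j$, with fiber $W$.
The normal bundle of $S$ is the sum of the $k$ lines that smooth the
nodes. Hence the normal bundle of $W$ in $\cG'$ has total Chern class
$\prod_j(1-\psi_j)$.

We claim that $W$ is the scheme-theoretic fiber. Let $\xi$ be a tangent
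vector to $\cG'$ at a point of $W$ with $d\varphi(\xi)=0$. Away from the
$z_j$, it induces a first-order variation $\dot f$ of $f$. There the map
to $X$ is the projectivization of $\varphi$, so $\dot f=0$.

Near the $j$-th node, write the universal curve as
$\zeta\zeta'=\sigma_j$, where $\zeta$ is a coordinate on the handle and
$\zeta'$ is one on the tooth. Substitute $\zeta'=\sigma_j/\zeta$ into
the universal map. We find that the polar part of $\dot f$ at $z_j$ is
$\xi(\sigma_j)v_j/\zeta$, where $v_j\in T_{f(z_j)}X$ is the derivative
of the tooth at the node. By Theorem \ref{minimal}, $v_j\neq0$. So
$\xi(\sigma_j)=0$ for all $j$, which means that $\xi$ is tangent to $S$.
The formula for $\varphi$ on $S$ now shows that $\xi$ does not move the
$z_j$. Hence $\xi$ is tangent to $W$, as claimed.

Segre classes are birational invariants \cite[Proposition 4.2]{Fulton},
so
$$
\mult_P(Z_d)=\int_Ws(W,\cG')=\int_W\prod_j\frac1{1-\psi_j}
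=\prod_j\int_{M_{f(z_j)}}\psi^{\ell-2}\geq2^k.\qedhere
$$
\end{proof}

As $x$ is very general, we may assume that $x\in X^\circ$.

\begin{theorem}\label{estimate}
Suppose that $X\not\cong\PP^n$. Let $f$ be a based map of degree $d_0$
whose splitting type satisfies $1\leq a\leq a_i\leq a'$ for some
integers $a,a'$ and all $i$. For $k\geq1$ put
$$
d=d_0+k\ell,\qquad \kappa=m\ell k,\qquad s=d-(n+1)a.
$$
Then
$$
G_d\geq\frac{2^k}{(a!)^{n+1}(a'+\kappa)^s}.
$$
\end{theorem}
\begin{proof}
Choose distinct $z_1,\dots,z_k\in\C$ with $f(z_j)\in X^\circ$. Put
$b=\prod_j(z-z_j)^{m\ell}$, which has degree $\kappa$, and $P=bP_f$. The
conditions on the $z_j$ and on the splitting type persist under small
based deformations of $f$. We construct $d$ polynomials to which Theorem
\ref{bezout} applies at $P$.

Order the coordinates of $\C^{N+1}$ so that the first $n+1$ of them are
local coordinates at $\hat x$ on the affine cone over $X$. For a vector
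of polynomials, let $J\in\C^{(n+1)a}$ collect the coordinates of weights
$1,\dots,a$ of its first $n+1$ entries.

The tangent space at $f$ to the space of based maps is
$H^0(f^*T_X(-\infty))=H^0(f^*E(-\infty))$. Under this identification,
the differential of $f\mapsto J(P_f)$ is the restriction of sections to
the subscheme $a\cdot\infty$. It is surjective, because
$H^1(f^*E\otimes\cO(-a-1))=0$. Multiplication by the monic polynomial
$b$ changes $J$ by an invertible affine map. Hence $f\mapsto J(bP_f)$ is
a submersion. After a small deformation of $f$, the value $J(P)$ is
general, and so the fiber of $J|_{Z_d}$ through $P$ has dimension $s$.

Next let $\dot P$ be a Zariski tangent vector to $Z_d$ at $P$. Every
element of $Z_d$ takes its values in the affine cone over $X$. Thus, for
$b(z)\neq0$, the vector $\dot P(z)$ is tangent to that cone at the
smooth point $P(z)$. In other words, $\dot P$ is a section of the
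subbundle
$$
f^*E\otimes\cO(\kappa)\subset\cO(md)^{N+1}
$$
that vanishes at $\infty$. If its coordinates of weight at most
$a'+\kappa$ are zero, it is a section of $f^*E\otimes\cO(-a'-1)$, and so
it is zero.

The coordinates of weight at most $a'+\kappa$ therefore embed a
neighborhood of $P$ in $Z_d$. Consequently $s$ general linear
combinations of them, together with $J$, define a map $Z_d\to\C^d$ for
which $P$ is isolated in its fiber. We conclude by Theorems
\ref{bezout}, \ref{positivity} and \ref{multiplicity}.
\end{proof}

We can now prove the result announced in the Introduction.

\begin{theorem}\label{main}
Let $X$ be a Fano manifold of dimension $n$. Suppose that $X$ is
K-semistable or, more generally, that its canonical extension is slope
semistable with respect to some ample class. Then
$$
\rho(X)\geq n+1,
$$
and equality holds if and only if $X\cong\PP^n$.
\end{theorem}
\begin{proof}
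By Theorem \ref{tianli}, the first hypothesis implies the second. Since
$\rho(\PP^n)=n+1$, we assume that $X\not\cong\PP^n$ and prove the strict
inequality. Fix $\eta>0$ so small that
$$
\theta:=\log2-\ell\log\bigl(1+(n+1)m\ell\eta\bigr)>0.
$$
Take the based maps of Theorem \ref{splitting}, and denote their degrees
by $d_0$. We apply Theorem \ref{estimate} with $a=a_n$, $a'=a_0$ and
$k=\lfloor\eta d_0\rfloor$. Both $a$ and $a'$ equal $d_0/(n+1)+o(d_0)$,
so
$$
s=\ell\eta d_0+o(d_0),\qquad d=(1+\ell\eta)d_0+O(1),\qquad
\frac{a'+\kappa}{a}\to1+(n+1)m\ell\eta.
$$
Since $d=(n+1)a+s$, we have $d!\geq((n+1)a)!\,((n+1)a)^s$. By Stirling's
formula,
\begin{align*}
d!\,G_d&\geq2^k\,\frac{((n+1)a)!}{(a!)^{n+1}}\,(n+1)^s
\Bigl(\frac{a}{a'+\kappa}\Bigr)^s\\
&=(n+1)^d\exp\bigl(\theta\eta d_0+o(d_0)\bigr).
\end{align*}
Theorem \ref{growth} now gives
$$
\rho(X)\geq(n+1)\exp\Bigl(\frac{\theta\eta}{1+\ell\eta}\Bigr)>n+1.
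\qedhere
$$
\end{proof}

\begin{example}[Flag varieties]
A flag variety $G/P$ is K\"ahler-Einstein. Indeed, let $\omega\in c_1$
be a K\"ahler form invariant under a maximal compact subgroup. Its Ricci
potential is invariant, hence constant. Therefore
$\rho(G/P)>\dim G/P+1$ in every Lie type and for every parabolic
subgroup, unless $G/P$ is a projective space.
\end{example}

\section{Lower bound for an arbitrary Fano manifold}\label{last}

Without any stability assumption, the same two steps give an inequality
in which the instability of $E$ limits how far \eqref{galkin} can fail.

\begin{theorem}\label{entropy}
Let $X$ be a Fano manifold, and let $p_0,\dots,p_n$ be the normalized
slopes of its canonical extension for any ample class. Then, with the
convention $0^0=1$,
$$
\rho(X)\geq\prod_{i=0}^np_i^{-p_i}.
$$
\end{theorem}
\begin{proof}
Let $f$ be a based map of degree $d$ and splitting type
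$a_0,\dots,a_n$. At $P_f$ the cone $Z_d$ is smooth, with tangent space
$H^0(f^*E(-\infty))$. The tangent vectors whose coordinates of weight
less than $j$ vanish form the subspace $V_j=H^0(f^*E(-j\cdot\infty))$.
We have $\dim V_j/V_{j+1}=\#\{i:a_i\geq j\}$. For each $j\geq1$, choose
that many coordinates of weight $j$ forming a basis of
$(V_j/V_{j+1})^\vee$. Together they are local coordinates on $Z_d$ at
$P_f$, and the product of their weights is $a_0!\cdots a_n!$. By
Theorems \ref{bezout} and \ref{positivity},
$$
d!\,G_d\geq\frac{d!}{a_0!\cdots a_n!}.
$$
Apply this to the maps of Theorem \ref{splitting}, and pass to a
subsequence along which $a_i/d\to q_i$. Theorem \ref{growth} and
Stirling's formula give $\log\rho(X)\geq-\sum q_i\log q_i$. By
\eqref{majorize}, the vector $(p_i)$ majorizes $(q_i)$. Since
$-t\log t$ is concave, $-\sum q_i\log q_i\geq-\sum p_i\log p_i$.
\end{proof}

\begin{example}
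If $T_X$ is slope semistable for some ample class, then every subsheaf
of $E$ has normalized slope at most $1/n$. Theorem \ref{entropy} then
gives $\rho(X)\geq1/p_0\geq n$.
\end{example}

\begin{remark}
K-semistability is not necessary for \eqref{galkin}, as the blow-up of
$\PP^2$ at a point shows. By Theorem \ref{main}, a counterexample must
have a canonical extension that is unstable for every ample class. We do
not know whether there is a counterexample of Picard number one.
\end{remark}

\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{99}

\bibitem{Araujo} C. Araujo, \emph{Rational curves of minimal degree and
characterizations of projective spaces}, Math. Ann. 335 (2006).

\bibitem{Braverman} A. Braverman, \emph{Instanton counting via affine
Lie algebras I}, CRM Proc. Lecture Notes 38 (2004).

\bibitem{Brion} M. Brion, \emph{Equivariant Chow groups for torus
actions}, Transform. Groups 2 (1997).

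\bibitem{CC} A. Caviedes Castro, \emph{Calabi quasimorphisms for
monotone coadjoint orbits}, arXiv:1507.06511.

\bibitem{CH} D. Cheong and M. Han, \emph{Galkin's lower bound conjecture
for Lagrangian and orthogonal Grassmannians}, Bull. Korean Math. Soc. 57
(2020).

\bibitem{CK} D. Cox and S. Katz, \emph{Mirror symmetry and algebraic
geometry}, Amer. Math. Soc., 1999.

\bibitem{ESSSW} L. Evans, L. Schneider, R. Shifler, L. Short and
S. Warman, \emph{Galkin's lower bound conjecture holds for the
Grassmannian}, Comm. Algebra 48 (2020).

\bibitem{Fulton} W. Fulton, \emph{Intersection theory}, second edition,
Springer, 1998.

\bibitem{Galkin} S. Galkin, \emph{The conifold point}, arXiv:1404.7388.

\bibitem{GGI} S. Galkin, V. Golyshev and H. Iritani, \emph{Gamma classes
and quantum cohomology of Fano manifolds: Gamma conjectures}, Duke Math.
J. 165 (2016).

\bibitem{GHIKLS} S. Galkin, J. Hu, H. Iritani, H. Ke, C. Li and Z. Su,
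\emph{Revisiting Gamma conjecture I: counterexamples and modifications},
arXiv:2405.16979.

\bibitem{Givental} A. Givental, \emph{Equivariant Gromov-Witten
invariants}, Int. Math. Res. Not. (1996).

\bibitem{GP} T. Graber and R. Pandharipande, \emph{Localization of
virtual classes}, Invent. Math. 135 (1999).

\bibitem{Hartshorne} R. Hartshorne, \emph{Ample vector bundles on
curves}, Nagoya Math. J. 43 (1971).

\bibitem{HKLS} J. Hu, H. Ke, C. Li and Z. Su, \emph{On Galkin's lower
bound conjecture}, preprint, 2024.

\bibitem{HKLY} J. Hu, H. Ke, C. Li and T. Yang, \emph{Gamma conjecture I
for del Pezzo surfaces}, Adv. Math. 386 (2021).

\bibitem{Ke} H. Ke, \emph{On Conjecture $\cO$ for projective complete
intersections}, Int. Math. Res. Not. (2024).

\bibitem{Kebekus} S. Kebekus, \emph{Families of singular rational
curves}, J. Algebraic Geom. 11 (2002).

\bibitem{Kollar} J. Koll\'ar, \emph{Rational curves on algebraic
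varieties}, Springer, 1996.

\bibitem{KollarLocal} J. Koll\'ar, \emph{Rationally connected varieties
over local fields}, Ann. of Math. 150 (1999).

\bibitem{LR} B. Lehmann and E. Riedl, \emph{Restricted tangent bundles
for general free rational curves}, Int. Math. Res. Not. (2023).

\bibitem{Li} Chi Li, \emph{On the stability of extensions of tangent
sheaves on K\"ahler-Einstein Fano/Calabi-Yau pairs}, Math. Ann. 381
(2021).

\bibitem{LLY} B. Lian, K. Liu and S.-T. Yau, \emph{Mirror principle I},
Asian J. Math. 1 (1997).

\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and
symplectic topology}, second edition, Amer. Math. Soc., 2012.

\bibitem{MR} V. Mehta and A. Ramanathan, \emph{Semistable sheaves on
projective varieties and their restriction to curves}, Math. Ann. 258
(1982).

\bibitem{Mori} S. Mori, \emph{Projective manifolds with ample tangent
bundles}, Ann. of Math. 110 (1979).

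\bibitem{Ou} W. Ou, \emph{On generic nefness of tangent sheaves}, Math.
Z. 304 (2023).

\bibitem{PRT} A. Patel, E. Riedl and D. Tseng, \emph{Moduli of linear
slices of high degree smooth hypersurfaces}, Algebra Number Theory 18
(2024).

\bibitem{Peternell} T. Peternell, \emph{Varieties with generically nef
tangent bundles}, J. Eur. Math. Soc. 14 (2012).

\bibitem{Tian} G. Tian, \emph{On stability of the tangent bundles of
Fano varieties}, Internat. J. Math. 3 (1992).

\end{thebibliography}

\end{document}
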